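# Positivity of fundamental solutions of hyperbolic operators: a linear threshold in all dimensions and the sharp threshold in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a homogeneous hyperbolic polynomial in $n$ variables. We prove that $p^{-\alpha}$ is completely monotone for every $\alpha\ge n-1$. The best previous bound was $4096n^2$, and the wave operator shows that no bound below $(n-2)/2$ is possible. For $n=4$ we prove the sharp bound $\alpha\ge1$. In particular, the forward fundamental solution of every homogeneous hyperbolic operator with constant coefficients in three space dimensions is a positive measure.

## 1. Introduction

A homogeneous real polynomial $p$ on $\mathbb R^n$ is *hyperbolic* with respect to $e$ if $p(e)>0$ and $t\mapsto p(x+te)$ has only real zeros for every $x\in\mathbb R^n$. The component $\mathcal C$ of $\{p\neq0\}$ containing $e$ is a convex cone, and $p$ is hyperbolic with respect to each of its points [5].

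For $\alpha>0$, the function $p^{-\alpha}$ on $\mathcal C+i\mathbb R^n$ is the Laplace transform of a tempered distribution $R_\alpha$ supported in the dual cone $\mathcal C^*$ [1, 4]. This is the *Riesz kernel*. For integer $\alpha$ it is the forward fundamental solution of $p(\partial)^\alpha$.

Call $\alpha$ *admissible* if $R_\alpha$ is a positive measure. By the Bernstein–Hausdorff–Widder–Choquet theorem [13, Theorem 2.2], this means that $p^{-\alpha}$ is completely monotone:
$$(-1)^kD_{v_1}\cdots D_{v_k}\,p^{-\alpha}\ge0\quad\text{on }\mathcal C\qquad(k\ge 0,\ v_1,\dots,v_k\in\mathcal C).$$
In particular, the set of admissible exponents is closed in $(0,\infty)$. Let $\alpha_*(n)$ be the infimum of all $a>0$ such that every $\alpha\ge a$ is admissible for every hyperbolic polynomial in $n$ variables.

### Previous results

- For the Lorentz form $x_1^2-x_2^2-\dots-x_n^2$, an exponent $\alpha>0$ is admissible exactly when $\alpha\ge(n-2)/2$. This goes back to M. Riesz; see [13, Theorem 1.9].
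- Scott and Sokal [13] determined the admissible exponents of determinants and asked whether an admissible exponent always exists. Michałek, Sturmfels, Uhler and Zwiernik [11, Conjecture 3.5] conjectured that it does.
- Kozhasov, Michałek and Sturmfels [8] proved this for the elementary symmetric polynomials $E_{r,n}$. They also showed that $\alpha\ge(n-r)/2$ is necessary when $r\ge2$.
- Wei [14] proved the conjecture in September 2026. He showed that every $\alpha\ge4096n^2$ is admissible, with a strictly log-concave kernel when the cone is pointed. His proof is a Gaussian approximation with relative error of order $n^2/\alpha$, and he showed that this error is already attained by the Lorentz form.

Thus it was known that $(n-2)/2\le\alpha_*(n)\le4096n^2$, and the order of growth was open.

### New results

**Theorem 1.** *Let $p$ be a homogeneous hyperbolic polynomial in $n$ variables, of any degree, and let $\alpha>0$.*

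*(a) If $\alpha\ge n-1$, then $\alpha$ is admissible. Hence $(n-2)/2\le\alpha_*(n)\le n-1$.*

*(b) If $n\le4$ and $\alpha\ge1$, then $\alpha$ is admissible. Hence $\alpha_*(4)=1$.*

*(c) If $\alpha\ge n+2$, then $R_\alpha$ is a log-concave measure.*

Part (a) settles the order of growth. Part (b), together with the Lorentz form, shows that *all* homogeneous hyperbolic operators on $\mathbb R^n$ have positive forward fundamental solutions if and only if $n\le4$. It applies, for example, to the specialized Vámos quartic, no power of which has a definite determinantal representation [9]. Complete monotonicity of such reciprocals is of interest in positive geometry [10]. The order in (c) is also optimal, since the Lorentz kernel is log-concave only for $\alpha\ge n/2$.

We do not determine $\alpha_*(n)$ exactly for $n=3$ or $n\ge5$. We also do not prove the conjectured threshold $(n-r)/2$ for $E_{r,n}$ [13, Conjecture 1.11], although (a) gives the right order for fixed $r$.

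Theorem 1 is derived from an inhomogeneous statement. A *real zero polynomial* on $\mathbb R^m$ is a real polynomial $P$ with $P(0)=1$ such that $t\mapsto P(t\xi)$ has only real zeros for every $\xi\in\mathbb R^m$.

**Theorem 2.** *Let $P$ be a real zero polynomial in $m\ge1$ variables. Suppose that $\alpha\ge m$, or that $m\le3$ and $\alpha\ge1$. Then $\xi\mapsto P(i\xi)^{-\alpha}$ is the Fourier transform of a probability measure. If $\alpha\ge m+2$, this measure is log-concave.*

### Method

Our approach has parallels with Kemppainen's treatment [7] of fractional diffusion-wave equations. He decides positivity of a fundamental solution on the transform side, using Bernstein's theorem and the Mellin transform in the radial variable. The dimension enters as a shift in that transform, and signs are read off from its leading singularity.

His Mellin transforms are explicit quotients of Gamma functions. Ours are not explicit, so we prove instead that they have no zeros. The leading singularity then determines their phase (Lemma 5). That information lets us integrate out one more variable at the cost of shifting the Mellin variable by one (Lemma 6).

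Two further classical ideas are used. The compatibility relations between integrals over lines go back to John [6], and the Newton flow in Lemma 6 is the usual device in Hadamard-type global inversion theorems.

## 2. Regular polynomials

Let $P$ be a real zero polynomial, and let $K$ be the component of $\{P\ne0\}$ containing $0$. The homogenization of $P$ is hyperbolic. By [5], $K$ is convex, and for $x\in K$ and real $\xi$,
$$P(x+t\xi)=P(x)\prod_l(1+t\lambda_l),\qquad\lambda_l=\lambda_l(x,\xi)\in\mathbb R.\tag{1}$$
So $P$ has no zero in the tube $K+i\mathbb R^m$. Powers of $P$ are defined by the logarithm that is real on $K$. If $K$ lies in the ball of radius $R$ about $0$, the two endpoints of each chord through $0$ give
$$|P(i\xi)|\ge1+|\xi|^2/R^2.\tag{2}$$

Call $P$ *regular* if $K$ is bounded and $\nabla P\ne0$ on $\partial K$.

By Nuij's theorem [12], every hyperbolic polynomial is a limit of strictly hyperbolic ones of the same degree, and these have nonzero gradient at every nonzero real zero. Boundedness of $K$ means that $\max_l\lambda_l(0,\xi)$ has a positive lower bound on the unit sphere. This condition is stable under small perturbations. Hence **every real zero polynomial with bounded $K$ is a limit of regular ones whose sets $K$ lie in a fixed ball.**

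Write $Q_x(\xi)=-\frac12D_\xi^2P(x)$.

**Lemma 3.** *Let $P$ be regular. For $x\in\partial K$, the form $Q_x$ is positive definite on the tangent hyperplane. In particular, $\overline K$ is strictly convex. Uniformly for $x\in K$,*
$$|P(x+i\xi)|\gtrsim P(x)+|D_\xi P(x)|+|\xi|^2\qquad(\xi\in\mathbb R^m),\tag{3}$$
*and, with the principal power on the right,*
$$P(x+i\xi)^{-\alpha}=\big(P(x)+iD_\xi P(x)+Q_x(\xi)\big)^{-\alpha}\,(1+O(|\xi|))\qquad(\xi\to0).\tag{4}$$

*Proof.* Near $x\in\partial K$, the set $K$ coincides with $\{P>0\}$. So $Q_x(\xi)\ge0$ for a tangent vector $\xi\neq0$. If $P$ vanished on the whole line $x+\mathbb R\xi$, the intersection of that line with $\partial K$ would be open and closed in the line, contradicting boundedness. Thus $P(x+t\xi)=ct^k+\cdots$ with $c\ne0$ and $k\ge2$.

Choose $u$ with $c'=D_uP(x)>0$. As $\sigma\downarrow0$, the real-rooted polynomials $\sigma^{-1}P(x+\sigma u+\sigma^{1/k}t\xi)$ converge to $ct^k+c'$. Hurwitz's theorem forces $k=2$.

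For $d=\deg P$, formula (1) gives
$$|P(x+i\xi)|\ge2^{-d/2}P(x)\prod_l(1+|\lambda_l|)\ge2^{-d/2}\sum_k\frac{|D_\xi^kP(x)|}{k!}.$$
For $x\in\overline K$ and $|\omega|=1$, both $\sum_{k\le2}|D^k_\omega P(x)|$ and $\sum_{k\ge2}|D^k_\omega P(x)|$ are positive. For the second sum, note that a line meeting $K$ contains two zeros of $P$, and tangent lines were treated above. By compactness both sums are bounded below. Using the first for $|\xi|\le1$ and the second for $|\xi|\ge1$ gives (3).

By (3), the cubic Taylor remainder is $O(|\xi|)\,|P(x+i\xi)|$. The path $P(x)+itD_\xi P(x)+t^2Q_x(\xi)$, $0\le t\le1$, avoids $(-\infty,0]$. Indeed, if $D_\xi P(x)=0$, then $Q_x(\xi)=\frac12P(x)\sum\lambda_l^2\ge0$. Continuing logarithms along this path gives (4). ∎

## 3. A nonvanishing Mellin transform

**Lemma 4.** *Let $f$ be a nonconstant real polynomial with only real zeros and $f(0)>0$. Let $j\ge0$ be an integer and $\gamma>j+1$. Then*
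$$\int_0^\infty r^jf(ir)^{-\gamma}\,dr\ne0 .$$

*Proof.* Let $X$ be the closed upper half-plane with $\infty$ added and the zeros of $f$ removed. Put $g(z)=z^jf(z)^{-\gamma}$ and $G(z)=\int_0^zg$. Give $X$ the length metric $|g(z)|\,|dz|$.

The point $\infty$ is at finite distance because $\gamma>j+1$. The zeros of $f$ are at infinite distance because $\gamma>1$. Hence closed bounded subsets of $X$ are compact, and there is a shortest path from $0$ to $\infty$. Its interior points differ from $0$ and $\infty$.

Near any such point, $G$ is an isometry onto a Euclidean disc or, at a real point, onto a half-disc. The latter holds because $g$ has locally constant argument on the real axis. Discs and half-discs are convex, so the image of the path under $G$ is locally straight. It is therefore a segment. Thus $|G(\infty)|$ equals the length of the path, which is positive. Finally, $G(\infty)$ is $i^{j+1}$ times the stated integral. ∎

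## 4. Two lemmas in the plane

Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. Let $h$ be smooth up to the boundary, positive in $\Omega$, and zero with nonzero gradient on $\partial\Omega$. Let $\kappa$ be continuous and positive on $\overline\Omega$. Put
$$\Lambda(u,\xi)=h(u)+iD_\xi h(u)+\kappa(u)|\xi|^2,$$
so that $|\Lambda|\asymp h+|D_\xi h|+|\xi|^2$.

A holomorphic function $J$ on $\Omega+i\mathbb R^2$ has **type $\gamma$** if, for some such $h$ and $\kappa$, the product $\Lambda(u,\xi)^\gamma J(u+i\xi)$

- is bounded, and
- tends to a positive limit $c(u_0)$ as $(u,\xi)\to(u_0,0)$, for every $u_0\in\partial\Omega$.

For $u\in\Omega$, $v\ne0$ and integers $0\le j<\gamma-1$, define the radial Mellin transforms
$$U_j(u,v)=i^{-j-1}\int_0^\infty r^jJ(u+irv)\,dr.\tag{5}$$
By Cauchy's estimates, $J$ and its derivatives are $O((1+|\xi|)^{-2\gamma})$, locally uniformly in $u$. This justifies the differentiations below. Integration by parts gives, for derivatives in $u$,
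$$D_vU_j=jU_{j-1}\quad(j\ge1),\qquad D_vU_0=J(u).\tag{6}$$

**Lemma 5 (the phase).** *Let $J$ have type $\gamma>j+1$ and be positive on $\Omega$. Fix $v\neq0$, and suppose $U_j(\cdot,v)$ has no zero in $\Omega$. Then on every chord $t\mapsto u+tv$ of $\Omega$, the function $U_j$ has a continuous argument that increases from $-(j+1)\pi$ to $0$ with positive derivative. Moreover:*

*(a) if $j=0$, then $\operatorname{Im}U_0<0$;*

*(b) if $j\ge1$, then $U_{j-1}$ and $U_j$ are linearly independent over $\mathbb R$ at each point;*

*(c) $\operatorname{Im}U_j$ is a polynomial of degree $j$ in $t$, and all its zeros lie in the open chord.*

*Proof.* **Step 1: comparison with a model.** Define $\widetilde U$ by (5), with $\Lambda(u,rv)^{-\gamma}$ in place of $J(u+irv)$. It has no zeros, by Lemma 4.

Let $u_k\to u_0\in\partial\Omega$. Put $h_k=h(u_k)$ and $\beta_k=D_vh(u_k)$, and define $\rho_k>0$ by $|\beta_k|\rho_k+\rho_k^2=h_k$. Then $\rho_k\to0$. Along a subsequence,
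$$\beta_k\rho_k/h_k\to\lambda,\qquad \rho_k^2/h_k\to\mu,\qquad|\lambda|+\mu=1.$$
Replace $r$ by $\rho_kr$ in (5). Dominated convergence, with majorant a multiple of $r^j(1+r)^{-\gamma}$, gives
$$i^{j+1}h_k^\gamma\rho_k^{-j-1}U_j(u_k,v)\to c(u_0)\int_0^\infty r^j\big(1+i\lambda r+\kappa(u_0)|v|^2\mu r^2\big)^{-\gamma}dr.$$
This limit is nonzero by Lemma 4. The same limit holds for $\widetilde U$, without the factor $c(u_0)$. Therefore $U_j/\widetilde U\to c(u_0)>0$ as $u\to u_0$.

Since $\overline\Omega$ is simply connected and $\partial\Omega$ is connected, $U_j/\widetilde U$ has a continuous argument that tends to $0$ on all of $\partial\Omega$.

**Step 2: the winding of the model.** The function $i^{j+1}\widetilde U(u)$ is a positive multiple of $\Phi(i\sigma(u))$, where
$$\Phi(w)=\int_0^\infty r^j(1+wr+r^2)^{-\gamma}dr,\qquad\sigma=\frac{D_vh}{|v|\sqrt{\kappa h}}.$$
A chord meets $\partial\Omega$ transversally, so $\sigma$ goes from $+\infty$ to $-\infty$ along it.

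The function $\Phi$ is holomorphic near $\{\operatorname{Re}w\ge0\}$ and has no zero on the imaginary axis, by Lemma 4. Rescaling $r$ by $|w|$ shows that
$$w^{j+1}\Phi(w)\to B(j+1,\gamma-j-1)>0$$
as $w\to\infty$ in that half-plane. By the argument principle, $\arg\Phi(i\sigma)$ increases by $(j+1)\pi+2\pi Z$ as $\sigma$ goes from $+\infty$ to $-\infty$. Here $Z\ge0$ is the number of zeros of $\Phi$ in the half-plane.

By Step 1, $U_j$ has a continuous argument $\theta(t)$ on the chord with end values $-(j+1)\pi$ and $2\pi Z$.

**Step 3: counting zeros.** For $0\le\psi<\pi$ put $f_\psi(t)=\operatorname{Im}(e^{-i\psi}U_j)$. By (6),
$$f_\psi^{(j+1)}=-j!\,J\sin\psi.$$

If $\psi>0$, Rolle's theorem allows at most $j+1$ zeros, counted with multiplicity. But $\theta$ takes at least $j+1+2Z$ distinct values congruent to $\psi$ modulo $\pi$. Hence $Z=0$, and all zeros of $f_\psi$ are simple.

If $\psi=0$, then $f_0$ is a nonzero polynomial of degree at most $j$ with at least $j$ distinct zeros on the chord. This proves (c), and again the zeros are simple.

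Every point of the chord is a zero of some $f_\psi$, and there $f_\psi'=\pm|U_j|\theta'$. So $\theta'$ never vanishes, and $\theta'>0$. This gives (a). It also gives (b), because $\theta'=j\operatorname{Im}(U_{j-1}/U_j)$. ∎

**Lemma 6 (integrating out one variable).** *Let $J$ have type $\gamma>j+2$ and be positive on $\Omega$. Suppose $U_{j+1}(u,v)\ne0$ for all $u\in\Omega$ and $v\ne0$. Then for every $(s,a)\in\Omega$,*
$$S=\int_0^\infty\!\!\int_{\mathbb R}r^jJ(s+ir,\,a+i\eta)\,d\eta\,dr\ne0.$$

*Proof.* Fix $s$. Let $(a_-,a_+)$ be the interval of those $a$ with $(s,a)\in\Omega$, and fix $a_0$ in it. On the strip $D=(a_-,a_+)\times\mathbb R$ define
$$H(a,b)=i^{-j-2}\int_0^\infty\!\!\int_{-\infty}^{br}r^jJ(s+ir,\,a+i\eta)\,d\eta\,dr.$$
Since $\partial_aJ=-i\partial_\eta J$,
$$H_a=-U_j\big((s,a),(1,b)\big),\qquad H_b=U_{j+1}\big((s,a),(1,b)\big).\tag{7}$$
By Lemma 5(b), $H:D\to\mathbb C$ is a local diffeomorphism.

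Locally uniformly in $a$, we have $H\to0$ as $b\to-\infty$, and $H\to i^{-j-2}S$ and $H_a\to0$ as $b\to+\infty$. In particular, $S$ does not depend on $a$.

Suppose that $S=0$. We first establish three properties of $H$.

**(i)** *As $|b|\to\infty$, $H\to0$ locally uniformly in $a$.* This is now immediate.

**(ii)** *As $|b|\to\infty$, $\operatorname{Im}H\to0$ uniformly on $(a_-,a_+)$. Moreover, $\operatorname{Im}H\ne0$ whenever $|b|$ is large and $a$ is close to $a_-$ or $a_+$.*

Put $v_b=(1,b)/|b|$. Then $|b|^{j+2}H_b=U_{j+1}((s,a),v_b)$. The line through $(s,a)$ with direction $v_b$ contains the point $u'=(s+(a_0-a)/b,\,a_0)$, which tends to $(s,a_0)$ uniformly in $a$.

On this line $\operatorname{Im}U_{j+1}$ is a polynomial. By (6), its Taylor coefficients at $u'$ are fixed multiples of $\operatorname{Im}U_l(u',v_b)$, $l\le j+1$, and these converge. Hence, uniformly on $(a_-,a_+)$,
$$|b|^{j+2}\operatorname{Im}H_b\to\Pi_\pm(a):=\operatorname{Im}U_{j+1}\big((s,a),(0,\pm1)\big)\qquad(b\to\pm\infty).$$
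Integrating from $\pm\infty$ gives
$$|b|^{j+1}\operatorname{Im}H\to\mp\,\Pi_\pm(a)/(j+1),$$
again uniformly. By Lemma 5(c), the polynomials $\Pi_\pm$ vanish at neither endpoint. This proves (ii).

**(iii)** *As $a\to a_\pm$, $|H|\to\infty$ uniformly for bounded $b$.*

We treat $a_+$; the other endpoint is symmetric. Let $t_k\downarrow0$ and $v_k=(1,b_k)\to v$. Put $u_0=(s,a_+)$, $u_t=(s,a_+-t)$ and $\beta_k=D_{v_k}h(u_0)$. Then $h(u_t)=c_1t+O(t^2)$ with $c_1>0$, and $D_{v_k}h(u_t)=\beta_k+O(t)$. It follows that
$$|\Lambda(u_t,rv_k)|\gtrsim t+|\beta_k|r+r^2\qquad(0<t\le a_+-a_0,\ r>0).$$
By (7), $H(a_+-t_k,b_k)$ differs by a bounded amount from a unimodular multiple of
$$T_k=\int_{t_k}^{a_+-a_0}\!\!\int_0^\infty r^jJ(u_t+irv_k)\,dr\,dt.$$

Define $\rho_k>0$ by $|\beta_k|\rho_k+\rho_k^2=t_k$. Then $\rho_k\to0$ and $\rho_k\gtrsim t_k$. Pass to a subsequence with $\beta_k\rho_k/t_k\to\lambda$ and $\rho_k^2/t_k\to\mu$, so that $|\lambda|+\mu=1$.

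Replace $(t,r)$ by $(t_k\tau,\rho_kr)$. The rescaled integrand is dominated by a multiple of $r^j(\tau+r)^{-\gamma}$ on $\tau\ge1$, $r>0$. This is integrable because $\gamma>j+2$. With $c_2=\kappa(u_0)|v|^2$ we obtain
$$\begin{aligned}t_k^{\gamma-1}\rho_k^{-j-1}T_k&\to c(u_0)\int_1^\infty\!\!\int_0^\infty r^j(c_1\tau+i\lambda r+c_2\mu r^2)^{-\gamma}\,dr\,d\tau\\&=\frac{c(u_0)}{c_1(\gamma-1)}\int_0^\infty r^j(c_1+i\lambda r+c_2\mu r^2)^{1-\gamma}\,dr.\end{aligned}$$
This is nonzero by Lemma 4, since $\gamma-1>j+1$. Therefore $|T_k|\gtrsim t_k^{\,j+2-\gamma}\to\infty$. Every sequence has such a subsequence, so (iii) follows.

**The contradiction.** Consider the flow of the smooth vector field $-(DH)^{-1}H$ on $D$. Along an orbit $z(t)=(a(t),b(t))$ we have $H(z(t))=e^{-t}H(z(0))$.

Every orbit exists for all $t\ge0$. To see this, suppose an orbit leaves every compact set as $t\uparrow T<\infty$. By (iii), $|b(t)|\to\infty$. By the first part of (ii), $\operatorname{Im}H(z(0))=0$, so $H$ is real along the orbit. By the second part of (ii), $a(t)$ stays away from $a_\pm$. Then (i) gives $H(z(0))=0$, so the orbit is stationary, which is absurd.

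The zeros of $H$ are isolated, so some line $b=b_0$ contains none. By (iii), $|H|\ge\delta$ on this line for some $\delta>0$. The open sets
$$O^\pm=\{|H|<\delta,\ \pm(b-b_0)>0\}$$
are disjoint and forward invariant. They are nonempty by (i), and every orbit enters one of them. The points whose orbits enter $O^+$ and those whose orbits enter $O^-$ therefore split the connected set $D$ into two nonempty disjoint open sets. This is impossible, so $S\ne0$. ∎

## 5. Induction on the dimension

Let $P$ be regular on $\mathbb R^M$. For a subspace $W$ of dimension $w<2\alpha$, put
$$J_W(z)=\int_WP(z+i\eta)^{-\alpha}\,d\eta,\qquad z\in K+i\mathbb R^M.$$
By (3) this is holomorphic. It is invariant under translation by $iW$, so its complex derivatives along $W$ vanish. We may therefore regard it as a function on the tube over $\pi K$, where $\pi$ is the orthogonal projection onto $W^\perp$.

**Lemma 7.** *On every two-dimensional affine plane in $W^\perp$ that meets $\pi K$, the function $J_W$ has type $\gamma=\alpha-w/2$.*

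*Proof.* For $u\in\pi\overline K$, let $x(u)$ maximize $P$ on $\overline K\cap(u+W)$. For interior $u$ the maximizer is unique, because $D_\xi^2\log P=-\sum\lambda_l^2<0$. For boundary $u$ the fibre is a single point, by strict convexity; compactness then shows that $x(\cdot)$ is continuous there.

In both cases $\nabla P(x(u))\perp W$, and $Q_{x(u)}$ is positive definite on $W$. By the implicit function theorem, $x(u)$ and $h(u)=P(x(u))$ are smooth up to the boundary, and $\nabla h(u)=\nabla P(x(u))$.

Let $\Omega$ be the section of $\pi K$ by the given plane. The plane contains an interior point, so the restriction of $h$ has nonzero gradient on $\partial\Omega$. For $u_0\in\partial\Omega$ with unit tangent $\tau$, set
$$\kappa(u_0)=\min_{\eta\in W}Q_{x(u_0)}(\tau+\eta).$$
This is continuous and positive by Lemma 3. Extend it to a continuous positive function on $\overline\Omega$.

For $\xi$ parallel to the plane, put $\delta=h(u)+|D_\xi h(u)|+|\xi|^2$. By (3),
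$$|P(x(u)+i(\xi+\eta))|\gtrsim\delta+|\eta|^2\qquad(\eta\in W).\tag{8}$$
Hence $|J_W(u+i\xi)|\lesssim\delta^{-\gamma}$, which is the required bound.

Now let $(u,\xi)\to(u_0,0)$ along a sequence. After passing to a subsequence, $(h+iD_\xi h)/\delta\to\zeta$ and $\xi/\sqrt\delta\to\xi'$. Since $|D_\xi h|\le\delta$, the vector $\xi'$ is a multiple of $\tau$. Also
$$\Lambda/\delta\to\zeta+\kappa(u_0)|\xi'|^2,$$
a nonzero number with nonnegative real part.

Replace $\eta$ by $\sqrt\delta\,\eta$. By (4), (8) and dominated convergence,
$$\delta^\gamma J_W(u+i\xi)\to\int_W\big(\zeta+Q_{x(u_0)}(\xi'+\eta)\big)^{-\alpha}d\eta=c(u_0)\big(\zeta+\kappa(u_0)|\xi'|^2\big)^{-\gamma}.$$
The equality follows by completing the square, with $c(u_0)=\int_W(1+Q_{x(u_0)}(\eta))^{-\alpha}d\eta>0$. Thus $\Lambda^\gamma J_W\to c(u_0)$. ∎

Let $U_j^W$ denote the transform (5) of $J_W$.

**Proposition 8.** *Let $W$ have dimension $w\le M-1$.*

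*(a) If $\alpha>w$, then $J_W>0$ on $K$.*

*(b) If $\alpha>w+j+1$, then $U_j^W(x,v)\ne0$ for all $x\in K$ and all nonzero $v\perp W$.*

*Proof.* We use induction on $w$. For $w=0$, part (a) is trivial, and part (b) is Lemma 4 with $f(z)=P(x+zv)$.

Let $w\ge1$, and write $W=W'\oplus\mathbb Re'$ with a unit vector $e'\perp W'$. Take $x\in K$ and a unit vector $v\perp W$. Restrict $J_{W'}$ to the plane through the projection of $x$ with directions $v,e'$. This restriction is positive by induction. By Lemma 7 it has type $\gamma=\alpha-(w-1)/2$.

If $\alpha>w$, then $\gamma>1$, and $U_0^{W'}$ has no zeros by induction. Lemma 5(a) gives
$$J_W(x)=-2\operatorname{Im}U_0^{W'}(x,e')>0.$$

If $\alpha>w+j+1$, then $\gamma>j+2$, and $U_{j+1}^{W'}$ has no zeros by induction. Lemma 6 gives
$$i^{j+1}U_j^W(x,v)=\int_0^\infty\!\!\int_{\mathbb R}r^jJ_{W'}(x+irv+i\eta e')\,d\eta\,dr\ne0.\qquad∎$$

### Proof of Theorem 2 for $\alpha\ge m$

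For $\varepsilon>0$ and $y\in\mathbb R^m$, put
$$q_\varepsilon(y)=(2\pi)^{-m}\int_{\mathbb R^m}P(i\xi)^{-\alpha}e^{iy\cdot\xi-\varepsilon|\xi|^2}\,d\xi.\tag{9}$$
By Fourier inversion and Lévy's continuity theorem, it suffices to prove $q_\varepsilon\ge0$. For the same reason we may assume $\alpha>m$.

Apply Proposition 8(a) with $M=m+1$ and $W=\mathbb R^m$. For every regular $\widetilde P$ on $\mathbb R^{m+1}$ it gives
$$\int_{\mathbb R^m}\widetilde P(i\xi,0)^{-\alpha}d\xi\ge0.\tag{10}$$
By the approximation in Section 2 and the bound (2), this extends to every real zero polynomial $\widetilde P$ with bounded $K$. Take
$$\widetilde P_l(z,z_{m+1})=P(z)\Big(1-\frac{y\cdot z}{l\alpha}\Big)^l\Big(1-\frac{\varepsilon(z\cdot z+z_{m+1}^2)}{l\alpha}\Big)^l.$$
As $l\to\infty$, the functions $\widetilde P_l(i\xi,0)^{-\alpha}$ converge to the integrand of (9). They are dominated by $(1+\varepsilon|\xi|^2/\alpha)^{-\alpha}$. Hence $q_\varepsilon(y)\ge0$.

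For log-concavity, let $\alpha>m+2$. Let $v\in\mathbb R^m$ be a unit vector, and put $W=\mathbb R^m\cap v^\perp$. For regular $\widetilde P$, Proposition 8(b) and Lemma 5(c), with $j=2$, show that the quadratic
$$2\operatorname{Im}U_2^W(tv,v)=-\int_{\mathbb R^m}(iv\cdot\xi-t)^2\,\widetilde P(i\xi,0)^{-\alpha}d\xi$$
has real zeros. The displayed identity is a contour shift.

Nonnegativity of the discriminant survives the same two limits, so
$$(D_vq_\varepsilon)^2\ge q_\varepsilon\,D_v^2q_\varepsilon .$$
The function $q_\varepsilon$ is strictly positive, being the convolution of a probability measure with a Gaussian. So it is log-concave. Weak limits of log-concave probability measures are log-concave [2], which allows $\varepsilon\downarrow0$ and $\alpha\downarrow m+2$. ∎

## 6. Proof of Theorem 2 for $m\le3$ and $\alpha\ge1$

By adding dummy variables we may take $m=3$. Fix $y$ and $\varepsilon$. Since $|P(i\xi)|\ge1$, the integral (9) depends continuously on $\alpha$ and on the real zero polynomial $P$. Multiplying $P$ by $1-\delta\,z\cdot z$ with small $\delta>0$ makes $K$ bounded. So we may assume that $P$ is regular and that $\alpha\ne3/2$. Put
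$$F(z)=P(z)^{-\alpha}e^{y\cdot z+\varepsilon z\cdot z},\qquad I=\int_{\mathbb R^3}F(x+i\xi)\,d\xi,\qquad A(x,v)=\int_{\mathbb R}r^2F(x+irv)\,dr$$
for $x\in K$ and $v\in S^2$. The number $I=(2\pi)^3q_\varepsilon(y)$ does not depend on $x$. The function $A$ is real, smooth and even in $v$. In polar coordinates, $I=\frac12\int_{S^2}A(x,v)\,dv$. We must show that $I\ge0$.

**Step 1.** *Every chord of $K$ with direction $v$ contains a point where $A(\cdot,v)\ge0$.*

By (1), for some real $b$,
$$F(x+\zeta v)=F(x)\,e^{b\zeta+\varepsilon\zeta^2}\prod_l(1+\lambda_l\zeta)^{-\alpha}=\int_{\mathbb R}e^{-\zeta t}f(t)\,dt .$$
Here $f$ is a positive multiple of the convolution of a Gaussian with scaled, possibly reflected, gamma densities of shape $\alpha$. For real $\zeta$, the integral converges exactly when $x+\zeta v\in K$.

Since $\alpha\ge1$, every factor in the convolution is log-concave, and hence so is $f$ [3]. The function $f$ is also positive, real analytic and integrable. Therefore $(\log f)'$ is strictly decreasing.

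Put $s=f'(0)/f(0)$. Then $e^{-st}f(t)$ is strictly log-concave with its maximum at $0$. It is therefore integrable, so $x+sv\in K$. Fourier inversion gives
$$A(x+sv,v)=-2\pi\,(e^{-st}f)''(0)\ge0.$$

**Step 2.** *For each $\delta>0$ there is $h_0\in(0,1)$ such that $A(x,v)\ge-\delta$ whenever $x\in K$, $P(x)\le h_0$ and $D_vP(x)=0$.*

Let $x_k\to x_0\in\partial K$ and $v_k\to v$, with $D_{v_k}P(x_k)=0$. Then $v$ is tangent at $x_0$. It suffices to show that $\liminf A(x_k,v_k)\ge0$.

If $\alpha>3/2$, rescale $r$ by $P(x_k)^{1/2}$. By (3) and (4),
$$P(x_k)^{\alpha-3/2}A(x_k,v_k)\to e^{y\cdot x_0+\varepsilon|x_0|^2}\int_{\mathbb R}r^2\big(1+Q_{x_0}(v)r^2\big)^{-\alpha}dr>0.$$

If $\alpha<3/2$, let $x_k'$ be the point given by Step 1 on the chord through $x_k$ with direction $v_k$. By strict convexity, $x_k'\to x_0$. By (3), $F$ extends continuously to $x_0+irv$ for $r\ne0$. Also by (3), the integrands defining $A$ are dominated by a multiple of $|r|^{2-2\alpha}e^{-\varepsilon r^2}$. So $A(x_k,v_k)$ and $A(x_k',v_k)\ge0$ have the same limit.

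**Step 3: a maximum principle.** For $x\in K$ and $\omega\in S^2$, define
$$\Psi(x,\omega)=\int_{\mathbb R^3}\log|\omega\times\xi|\;F(x+i\xi)\,d\xi.$$
This function is real and continuous. The weight is constant in the direction $\omega$. By Cauchy's theorem, $\Psi(x,\omega)$ is therefore unchanged when $x$ moves along its chord in that direction.

In polar coordinates,
$$\Psi(x,\omega)=c(x)+\frac12\int_{S^2}\log|\omega\times v|\,A(x,v)\,dv,$$
where $c(x)$ does not depend on $\omega$. On the sphere,
$$\Delta_\omega\log|\omega\times v|=2\pi(\delta_v+\delta_{-v})-1.$$
Hence $\Psi$ is smooth in $\omega$, and
$$\Delta_\omega\Psi(x,\omega)=2\pi A(x,\omega)-I.\tag{11}$$

Fix $\delta>0$. Let $(x,\omega)$ maximize $\Psi$ on the compact set $K'\times S^2$, where $K'=\{x\in K:P(x)\ge h_0\}$. There are two cases.

- *The chord through $x$ with direction $\omega$ contains a point where $P>h_0$.* Choose $x'$ on this chord with $A(x',\omega)\ge0$. All lines through $x'$ with direction near $\omega$ meet $K'$. So $\Psi(x',\cdot)$ has a local maximum at $\omega$, and (11) gives $I\ge0$.
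- *It contains no such point.* Then $P(x)=h_0$ and $D_\omega P(x)=0$. Since $\Psi(x,\cdot)$ has a maximum at $\omega$, (11) and Step 2 give $I\ge-2\pi\delta$.

As $\delta$ is arbitrary, $I\ge0$. This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

Homogeneity saves one variable, because the radial Mellin integral contributes only a positive Gamma factor.

**Lemma 9.** *Let $p$ be hyperbolic of degree $d$ in $m+1$ variables, and let $d\alpha>m\ge1$. Suppose that $P(i\xi)^{-\alpha}$ is the Fourier transform of a probability measure for every real zero polynomial $P$ in $m$ variables. Then $\alpha$ is admissible for $p$.*

*Proof.* Choose coordinates $(t,z)\in\mathbb R\times\mathbb R^m$ with $e=(1,0)$, and normalize $p(e)=1$. Let $(u,v)$ be the dual coordinates. Since $e$ is interior to $\mathcal C$, we have $|v|\lesssim u$ on $\mathcal C^*$.

The distribution $R_\alpha$ is homogeneous of degree $d\alpha-m-1$. Euler's equation in the coordinates $(u,w)=(u,v/u)$ therefore gives a compactly supported distribution $\rho$ on $\mathbb R^m$ with
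$$\langle R_\alpha,\varphi\rangle=\int_0^\infty u^{d\alpha-1}\langle\rho(w),\varphi(u,uw)\rangle\,du$$
away from the origin. The identity also holds at the origin. Indeed, the difference of the two sides is supported there and is homogeneous of degree greater than $-m-1$, so it vanishes. It remains to prove $\rho\ge0$.

For $c\in\mathbb R^m$, the polynomial $P_c(z)=p(1-c\cdot z,\,z)$ is a real zero polynomial. With $\widehat\rho(\xi)=\langle\rho,e^{-i\xi\cdot w}\rangle$,
$$P_c(i\xi)^{-\alpha}=\int_0^\infty u^{d\alpha-1}e^{-u}\,e^{iuc\cdot\xi}\,\widehat\rho(u\xi)\,du.$$
Let $0\le\psi\in C_c^\infty(\mathbb R^m)$. By hypothesis and Fubini's theorem,
$$\begin{aligned}0&\le\int\psi(c)\int e^{-\varepsilon|\xi|^2}P_c(i\xi)^{-\alpha}\,d\xi\,dc\\&=\int_0^\infty u^{d\alpha-m-1}e^{-u}\int e^{-\varepsilon|\xi|^2/u^2}\,\widehat\psi(-\xi)\,\widehat\rho(\xi)\,d\xi\,du.\end{aligned}$$
The function $\widehat\rho$ grows at most polynomially, and $d\alpha>m$. So as $\varepsilon\downarrow0$ the right side tends to
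$$(2\pi)^m\,\Gamma(d\alpha-m)\,\langle\rho,\psi\rangle .$$
Hence $\langle\rho,\psi\rangle\ge0$. ∎

We may assume that $p$ has degree $d\ge1$.

**(a)** The case $n=1$ is the gamma integral. For $n\ge2$ and $\alpha>m=n-1$, apply Theorem 2 and Lemma 9. The endpoint $\alpha=n-1$ follows because the admissible set is closed.

**(b)** By adding dummy variables we may take $n=4$. If $d\ge3$ and $\alpha>1$, then $d\alpha>3$, so Theorem 2 and Lemma 9 apply with $m=3$. The endpoint $\alpha=1$ follows by closedness. The case $d=1$ is the gamma integral. If $d=2$, then in suitable coordinates $p=t^2-z_1^2-\dots-z_k^2$ with $k\le3$. Every $\alpha\ge1$ is then admissible by the result on Lorentz forms quoted in the introduction. The same result gives $\alpha_*(4)\ge1$.

**(c)** Apply Theorem 2 to $P(z)=p(e+z)/p(e)$ with $m=n$. The resulting probability measure is $p(e)^\alpha e^{-e\cdot y}R_\alpha(dy)$, and it is log-concave. Multiplication by the exponential of a linear function preserves log-concavity, so $R_\alpha$ is log-concave. ∎
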